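\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{cor}[thm]{COROLLARY}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\Zi}{\mathbb Z/p^\infty}
\newcommand{\Oi}{\Omega^\infty_0}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\title{The Exact Multiplicity in Steenrod's Problem\\ on the Realization of Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the 1940's, N.E. Steenrod asked whether every integral homology class is the image of the fundamental class of a closed oriented manifold. R. Thom showed that this can fail, but that it becomes true after the class is multiplied by an integer depending only on its dimension $n$. The least such integer was known for $n<24$. In this paper we prove that, for every $n$, it is the odd part of $\lfloor (n-1)/2\rfloor!$. For stably complex manifolds the least integer is $\lfloor (n-1)/2\rfloor!$ itself. For stably framed manifolds it is $\lfloor n/2\rfloor!$ up to a power of 2.
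\end{abstract}

\section{Introduction}

The goal of this paper is to find, in every dimension, the exact multiplicity needed to represent all integral homology classes by manifolds. The proof has three ingredients. The first is a sequence of finite spectra $A_i$, integral forms of the Brown-Gitler spectra, to which the homology classes of all spaces lift in dimensions up to $2i+1$. The second is an Adams spectral sequence calculation of maps from $A_i$ to the Brown-Peterson spectrum $BP$. These two settle the problem at a prime $p$ in all dimensions not divisible by $2p$. The third is an argument with Pontrjagin powers that handles the dimensions $2m$ with $p\mid m$, where the first two give an answer that is too large by the $p$-part of $m$.

Our motivation comes from the paper \cite{BMM} of Brumfiel, Medina-Mardones and Morgan. Their coboundary formulae for the Adem relations belong to a program, prompted by questions of Kapustin, of describing bordism invariants by cochains. The simplest invariants of this kind are obtained by evaluating an $\mathbb R/\ZZ$-valued cocycle on a fundamental class. A cocycle that is not a coboundary can nevertheless vanish on every manifold. This is caused by Steenrod operations, and then by operations of higher and higher order. We measure the combined effect of all of these operations. Our methods are homotopy theoretic, and do not require cochain formulae for them.

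We begin with the history of the problem, and then state the results and outline the proofs.

\subsection{Steenrod's Problem}

\paragraph{0.1.1} For $n\ge1$, let $k^{SO}(n)$ be the least positive integer $k$ with the following property. For every space $X$ and every $z\in H_n(X;\ZZ)$ there are a closed oriented smooth manifold $M$ and a map $f\colon M\to X$ with $f_*[M]=kz$. Define $k^U(n)$ and $k^{fr}(n)$ in the same way, using stably complex and stably framed manifolds. Thus $k^{fr}(n)$ is the best universal exponent for the cokernel of the stable Hurewicz map $\pi_n^s(X)\to H_n(X;\ZZ)$.

\paragraph{0.1.2} Steenrod's question, recorded in \cite{E}, was whether $k^{SO}(n)=1$. Thom \cite{T} proved that $k^{SO}(n)$ is finite, and used the reduced power $P^1$ to show that $3$ divides $k^{SO}(7)$. It follows from the structure of oriented bordism at the prime 2 that $k^{SO}(n)$ is odd \cite{W}. The best general upper bound has been the one found independently by Brumfiel and Buchstaber in 1969 (see \cite{Bu} and the introduction of \cite{R}). It says that $k^{SO}(n)$ divides
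\[
\prod_{p\ \mathrm{odd}}p^{\lfloor (n-2)/(2p-2)\rfloor}.
\]
In 2023, Rozhdestvenskii \cite{R} proved that the odd part of $\lfloor(n-1)/2\rfloor!$ divides $k^{SO}(n)$, and that equality holds for $n<24$. He obtained analogous results for $k^U(n)$. To our knowledge the values for general $n$ have not been determined before.

\subsection{The Main Theorems}

\paragraph{0.2.1} Our main result is that the lower bound is the answer in all dimensions.

\begin{thm}\label{main}
For every $n\ge1$ we have
\[
k^U(n)=\Big\lfloor\frac{n-1}{2}\Big\rfloor!\,,\qquad\qquad
k^{SO}(n)=\text{the odd part of }\Big\lfloor\frac{n-1}{2}\Big\rfloor!\,.
\]
\end{thm}

The classes in $H^n(X;\mathbb R/\ZZ)$ that vanish on all closed oriented manifolds mapping to $X$ form the character group of the cokernel of $\Omega_n^{SO}(X)\to H_n(X;\ZZ)$. So the theorem also gives the exact universal exponent of this group of cocycle invariants. See \cite{STZ} for the connection between Steenrod's problem and invertible phases of matter.

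\paragraph{0.2.2} Away from the prime 2, it costs very little more to ask for a framed manifold.

\begin{thm}\label{framed}
For every $n\ge1$, the odd part of $k^{fr}(n)$ is the odd part of $\lfloor n/2\rfloor!$.
\end{thm}

\begin{cor}\label{hur}
Let $p$ be an odd prime and $n\geq2$. For every infinite loop space $Z$, the kernel of the Hurewicz map $\pi_n(Z)\otimes\Zp\to H_n(Z;\Zp)$ is annihilated by $\lceil n/2\rceil!$. No smaller power of $p$ works for all $Z$.
\end{cor}

For example, the corollary applies to the map $K_n(R)\to H_n(GL(R);\ZZ)$ for any ring $R$. Bounds for the Hurewicz maps of arbitrary connective spectra, which cannot use the instability of spaces, were given by Mathew \cite{Ma}. We do not determine the 2-primary part of $k^{fr}(n)$.

\subsection{The Method}

\paragraph{0.3.1} Section 1 restates the problem in terms of the $k$-invariant of one infinite loop space, and reviews Brown-Gitler spectra. Section 2 constructs the $A_i$ and proves Theorem \ref{framed}. Section 3 produces a map $A_i\to BP$ whose degree is the $p$-part of $i!$, and shows that certain maps to $BP$ of high Adams filtration are zero. Section 4 treats the dimensions $2m$ with $p\mid m$. Two counting arguments are deferred to an appendix.

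\paragraph{0.3.2} The idea of Section 4 comes from Chern classes. The Newton class $s_m\in H^{2m}(BU;\ZZ)$ takes the value $\pm m!$ on a generator of $\pi_{2m}BU$. It is divisible by $m$ modulo decomposables, which is why $c_m$ takes the smaller value $\pm(m-1)!$. We show that the same thing happens, at each prime, on the space that governs Steenrod's problem. The difficulty is that the cohomology of that space may contain torsion. The vanishing theorem of Section 3 shows that this torsion does not affect the classes we need.

\paragraph{0.3.3} Integral Brown-Gitler spectra, and the surjectivity property in Theorem \ref{BGint}, are not new. See Mahowald \cite{Mah}, Kane \cite{K}, Goerss-Jones-Mahowald \cite{GJM} and Cohen-Davis-Goerss-Mahowald \cite{CDGM}. We give a construction with proofs because we need specific cofibre sequences relating them to the mod $p$ spectra. The Margolis homology calculation in \S3.1.1 is familiar from work on $bo$-resolutions. The oriented and complex lower bounds are Rozhdestvenskii's, and we include a short proof. What is new is the upper bounds.

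\section{Duality and Brown-Gitler Spectra}

In this section we fix notation, describe the universal obstruction to realizing homology classes, and prove the lower bounds. We then recall the theorem of Goerss, Lannes and Morel and draw some consequences.

\subsection{The Universal Obstruction}

\paragraph{1.1.1} Fix a prime $p$, let $\nu$ be the $p$-adic valuation, and set $q=2p-2$. All spectra are $p$-local and $S$ is the sphere spectrum. Spaces are pointed and connected, and generalized homology is reduced. Ordinary homology and cohomology have $\FF_p$ coefficients unless others are shown. A mod $p$ cohomology class is \emph{integral} if it lifts to $\Zp$ coefficients. We write $\Oi E$ for the base point component of $\Omega^\infty E$.

For an abelian group $G$ put $G^\vee=\Hom(G,\Zi)$. For a spectrum $E$, define $IE$ and $I_\QQ E$ by
\[
[X,\Sigma^nIE]=E_n(X)^\vee,\qquad [X,\Sigma^nI_\QQ E]=\Hom(E_n(X),\QQ).
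\]
The Anderson dual $I_\ZZ E$ is defined by the natural cofibre sequence
\begin{equation}\label{anderson}
I_\ZZ E\to I_\QQ E\to IE\to\Sigma I_\ZZ E .
\end{equation}
On spectra with finite homotopy groups, $I\simeq\Sigma I_\ZZ$ is a contravariant self-equivalence.

\paragraph{1.1.2} Let $R$ be a connective spectrum with a map $R\to H\Zp$ that is an isomorphism on $\pi_0$, and let $F$ be the fibre. We say that $R$ \emph{realizes $d$ in dimension $n$} if $d\cdot H_n(X;\Zp)$ is contained in the image of $R_n(X)$ for every space $X$. By suspending $X$, this implies the same statement in lower dimensions.

Put $X_0=\Oi\Sigma^{n-1}IF$. There is a principal fibration
\[
K(\Zi,n-1)\to\Oi\Sigma^{n-1}IR\to X_0,
\]
with $k$-invariant $\kappa\in H^n(X_0;\Zi)$. Let $Y_n(R)$ be the simply connected cover of $\Oi\Sigma^nI_\ZZ R$.

\begin{lem}\label{dual}
For $n\ge3$ the following are equivalent.
\begin{itemize}
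\item[(a)] $R$ realizes $d$ in dimension $n$.
\item[(b)] $d\kappa=0$.
\item[(c)] Some class in $H^{n-1}(\Oi\Sigma^{n-1}IR;\Zi)$ induces multiplication by $d$ on $\pi_{n-1}=\Zi$.
\end{itemize}
If the groups $\pi_*R$ are finitely generated, free, and zero in odd degrees, these are also equivalent to the following.
\begin{itemize}
\item[(d)] Some class in $H^n(Y_n(R);\Zp)$ induces multiplication by $d$ on $\pi_n=\Zp$.
\end{itemize}
\end{lem}

\begin{proof}
A map $X\to X_0$ is the same as a homomorphism $F_{n-1}(X)\to\Zi$. It pulls $\kappa$ back to the composite of this homomorphism with the boundary map $H_n(X;\Zp)\to F_{n-1}(X)$. Such homomorphisms separate elements, and we may take $X=X_0$. So (a) and (b) are equivalent. The fundamental class of the fibre transgresses to $\kappa$, so (b) and (c) are equivalent.

In the same way, (d) says that $dk=0$, where $k\in H^{n+1}(Y';\Zp)$ is the top $k$-invariant of $Y_n(R)$ and $Y'$ is the preceding Postnikov stage. By \eqref{anderson}, $X_0$ is the fibre of the rationalization of $Y'$, and $k$ restricts to the Bockstein of $\pm\kappa$. This Bockstein is injective, since $X_0$ is rationally acyclic. The map $X_0\to Y'$ is a mod $p$ homology equivalence and $Y'$ has finite type over $\Zp$. Comparing with $p$-adic coefficients shows that this map is injective on $\Zp$ cohomology. So $k$ and $\kappa$ have the same order.
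\end{proof}

\paragraph{1.1.3} Here are the lower bounds.

\begin{lem}\label{lower}
If $BP$ realizes $d$ in dimension $n$, then $\nu(d)\ge\nu(\lfloor(n-1)/2\rfloor!)$. If $S$ realizes $d$ in dimension $n$, then $\nu(d)\ge\nu(\lfloor n/2\rfloor!)$.
\end{lem}

\begin{proof}
For the first statement we may assume $n\geq3$. By the Todd orientation, $ku$ also realizes $d$. Since $I_\ZZ KU\simeq KU$, the space $Y_n(ku)$ is the $n$th Postnikov stage of $BU$ if $n=2m$, and of $SU$ if $n=2m+1$. By Bott's divisibility theorem, the Hurewicz image of $\pi_n$ is divisible by $(m-1)!$ in the first case and by $m!$ in the second. Now apply Lemma \ref{dual}(d).

For the second statement let $m=\lfloor n/2\rfloor$. The Chern character of the reduced Hopf bundle on $\mathbb CP^m$ takes integer values on stably spherical classes, and its value on the fundamental class is $\pm1/m!$.
\end{proof}

\subsection{Brown-Gitler Spectra}

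\paragraph{1.2.1} Write $\xi_k$ $(k\ge1)$ and $\tau_k$ $(k\ge0)$ for the \emph{conjugates} of Milnor's generators of $H_*H\FF_p$. Their degrees are $2p^k-2$ and $2p^k-1$. If $p=2$, let $\xi_k=\zeta_k^2$ and $\tau_k=\zeta_{k+1}$, where the $\zeta_k$ are the conjugate polynomial generators. In all cases the monomials that are square-free in the $\tau_k$ form a basis. Give $\xi_k$ and $\tau_k$ weight $p^k$.

Let $M_i$ be the span of the monomials of weight at most $i$. Let $N_i\subset M_i$ be the span of those not involving $\tau_0$, so that $\bigcup N_i=H_*H\Zp$. These are comodules over the dual Steenrod algebra. For $i\ge1$ they lie in degrees at most $2i-1$.

\paragraph{1.2.2} For a spectrum $E$, let $D_*(E)$ be the Dieudonn\'e module of the bicommutative Hopf algebra $H=H_*(\Oi E)$. We use the following standard facts \cite{Sch,G}. The Dieudonn\'e functor is exact on Hopf algebras. It has operators $F$ and $V$, which multiply and divide degrees by $p$, with $FV=VF=p$. The kernel of $V$ is the space $PH$ of primitives, and the cokernel of $F$ is the space $QH$ of indecomposables. If $p$ is odd and $p\nmid i$, then $V=0$ on $D_{2i}$.

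For $i\ge1$, let $B_i$ be the Brown-Gitler spectrum \cite{BG} called $B(2i)$ in \cite{G}. It is a finite spectrum with finite homotopy groups, with a map $B_i\to H\FF_p$ identifying $H_*B_i$ with $M_i$. In particular $H^*B_i$ is a cyclic module over the Steenrod algebra. The theorem of Goerss, Lannes and Morel \cite{GLM,G} gives an isomorphism, natural in all spectra $E$,
\begin{equation}\label{GLM}
(B_i)_{2i}(E)\cong D_{2i}(E).
\end{equation}
Let $T_i$ be the $2i$-fold suspension of the Spanier-Whitehead dual of $B_i$, and set
\[
U_i=\Sigma^{2i}IB_i,\qquad K_i=\Oi U_i .
\]
Then $[T_i,E]=D_{2i}(E)$ and $[E,U_i]=D_{2i}(E)^\vee$. The top homotopy group of $K_i$ is $\pi_{2i}=\ZZ/p$.

\begin{lem}\label{basic}
\begin{itemize}
\item[(i)] $T_i$ is a retract of the suspension spectrum of a space.
\item[(ii)] As a space, $K_i$ is a finite product of spaces $K(\ZZ/p,r)$.
\item[(iii)] If $p$ is odd, $p^{\nu(i)+1}$ annihilates the identity map of $B_i$.
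\end{itemize}
\end{lem}

\begin{proof}
(i): The counit $\Sigma^\infty\Oi E\to E$ has a section after applying $\Oi$, so it is surjective on $D_{2i}$. Take $E=T_i$ and lift the identity.

(ii): Choose a map $K_i\to K$, injective on homology, with $K$ a product of spaces $K(\ZZ/p,r)$, $r\geq 1$. The homology of $\Omega^\infty\Sigma^\infty X$ is the free allowable Dyer-Lashof algebra on $\widetilde H_*X$ \cite[I.4]{CLM}. So $D_{2i}(\Sigma^\infty K_i)\to D_{2i}(\Sigma^\infty K)$ is injective. Dually, the counit $\Sigma^\infty K_i\to U_i$ extends over $\Sigma^\infty K$, which means that $K_i$ is a retract of $K$. Hence its mod $p$ Hurewicz map is injective, and the claim follows.

(iii): On $D_{2i}$ we have $p^{\nu(i)+1}=F^{\nu(i)+1}V^{\nu(i)+1}=0$. Apply this to the identity of $T_i$.
\end{proof}

\paragraph{1.2.3} The next lemma says that one suitable class on $K_i$ accounts for all indecomposable classes of degree $2i$ on all infinite loop spaces.

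\begin{lem}\label{span}
Let $y\in H^{2i}(K_i)$ be non-zero on $\pi_{2i}K_i$. If $\Oi E$ has finite type, then $H^{2i}(\Oi E)$ is spanned by decomposables and the classes $\theta^*y$, for maps of spectra $\theta\colon E\to U_i$.
\end{lem}

\begin{proof}
A self-map of $B_i$ that is non-zero on $\pi_0$ is an equivalence, because $H^*B_i$ is cyclic. So the finite ring $\mathcal E=[U_i,U_i]$ is local, and its maximal ideal consists of the maps that are zero on $\pi_{2i}$. The $\mathcal E$-module $D_{2i}(U_i)=\mathcal E^\vee$ therefore has a socle of order $p$, which lies in every non-zero submodule. The Hurewicz class $h\in PH_{2i}(K_i)\subset D_{2i}(U_i)$ is non-zero and is killed by the maximal ideal. So it generates the socle.

Let $w\in PH_{2i}(\Oi E)\subset D_{2i}(E)$ be non-zero. The elements $\theta_*w$ form an $\mathcal E$-submodule of $D_{2i}(U_i)$. It is non-zero since $[E,U_i]=D_{2i}(E)^\vee$. Hence $\theta_*w=h$ for some $\theta$, and then $\langle\theta^*y,w\rangle\ne0$. The primitives in homology are dual to the indecomposables in cohomology, so this proves the lemma.
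\end{proof}

\section{The Spectra $A_i$}

We now build integral versions of the $B_i$, by repeatedly lifting the Bockstein. Theorem \ref{framed} follows quickly from the resulting cofibre sequences.

\subsection{The Construction}

\paragraph{2.1.1} Let $A_0=S$, with the unit map to $H\Zp$.

\begin{thm}\label{BGint}
For $i\ge1$ there are finite spectra $A_i$, and cofibre sequences
\begin{equation}\label{cof}
A_{i-1}\to A_i\to B_i\xrightarrow{\ \partial\ }\Sigma A_{i-1}
\end{equation}
mapping to the sequence $H\Zp\xrightarrow{p}H\Zp\to H\FF_p\to\Sigma H\Zp$, with the following properties.
\begin{itemize}
\item[(i)] The map $A_i\to H\Zp$ identifies $H_*A_i$ with $N_i$. It is a rational equivalence and an isomorphism on $\pi_0$.
\item[(ii)] $A_i$ realizes $1$ in dimension $2i+1$.
\end{itemize}
\end{thm}

\begin{proof}
Both properties hold for $A_0$. Assume them for $A_{i-1}$. The composite $B_i\to H\FF_p\to\Sigma H\Zp$ is an element of $H_{2i-1}(T_i;\Zp)$. By Lemma \ref{basic}(i) and property (ii) for $A_{i-1}$, it lifts to $(A_{i-1})_{2i-1}(T_i)$. Such a lift is a map $\partial$. Let $A_i$ be its fibre, with an induced map to $H\Zp$.

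On homology, $\partial$ is differentiation with respect to $\tau_0$. So we have an exact sequence
\begin{equation}\label{ses}
0\to N_i\to M_i\to\Sigma N_{i-1}\to0,
\end{equation}
and $H_*A_i=N_i$. Since $B_i$ is rationally trivial, (i) follows.

For (ii), use the notation of \S1.1.2 with $R=A_i$ and $n=2i+1$. Consider the composite
\begin{equation}\label{Kmap}
K_i\to\Oi\Sigma^{2i}IA_i\to X_0 .
\end{equation}
By Lemma \ref{count} of the appendix, $\pi_kA_i\to\pi_kB_i$ is injective for $0<k<2i$. Dually, \eqref{Kmap} is surjective on homotopy groups. By Lemma \ref{basic}(ii) we can choose a product of Eilenberg-MacLane spaces, and a map from it to $K_i$, whose composite with \eqref{Kmap} is an isomorphism on homotopy groups. So \eqref{Kmap} has a section up to homotopy. The class $\kappa$ vanishes on the middle space of \eqref{Kmap}. Hence $\kappa=0$, and Lemma \ref{dual} gives (ii).
\end{proof}

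\paragraph{2.1.2} By Lemma \ref{dual}(c) we can fix, for each $i\geq 1$, a class
\[
\gamma_i\in H^{2i}(\Oi\Sigma^{2i}IA_i;\Zi)
\]
that restricts to the fundamental class of $K(\Zi,2i)$. We also write $\gamma_i$ for its pullback to $K_i$, which is non-zero on $\pi_{2i}K_i$.

The map $A_i\to H\Zp$ identifies $\Sigma^{2i}I_\QQ A_i$ with $\Sigma^{2i}H\QQ$. The pullback of $\gamma_i$ along $\Sigma^{2i}I_\QQ A_i\to\Sigma^{2i}IA_i$ is then the reduction of the fundamental class of $K(\QQ,2i)$. This gives the following criterion, which we use twice in Section 4.
\begin{quote}
$(*)$ If the composite of a map $E\to U_i$ with $U_i\to\Sigma^{2i}IA_i$ lifts to a map $s\colon E\to\Sigma^{2i}H\QQ$, then the pullback of $\gamma_i$ to $\Oi E$ is the reduction of the rational class $s$.
\end{quote}

\subsection{Framed Manifolds}

\paragraph{2.2.1} The \emph{degree} of a map from $A_i$ to $S$, $BP$ or $A_j$ is its effect on $\pi_0=\Zp$. We have $H^0(A_i;\Zp)=\Zp$. So if there is a map $A_i\to R$ of degree $d$, then $R$ realizes $d$ in dimension $2i+1$.

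\begin{proof}[Proof of Theorem \ref{framed}]
Let $p$ be odd. By Lemma \ref{basic}(iii), $p^{\nu(i)+1}\partial=0$. So $p^{\nu(i)+1}$ times the identity of $A_{i-1}$ extends over the degree $p$ map $A_{i-1}\to A_i$. The extension $A_i\to A_{i-1}$ has degree $p^{\nu(i)}$. Composing these maps gives a map $A_m\to S$ of degree $p^{\nu(m!)}$. Thus $S$ realizes $m!$ in dimensions $2m$ and $2m+1$. The lower bound is in Lemma \ref{lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hur}]
Let $d=\lceil n/2\rceil!$ and $W=\Oi\Sigma^nIS$. By Theorem \ref{framed} in dimension $n+1$ and Lemma \ref{dual}(c), a class in $H^n(W;\Zi)$ induces multiplication by $d$ on $\pi_nW=\Zi$. We may take $Z$ connected and $p$-local. Every homomorphism $\chi\colon\pi_nZ\to\Zi$ is induced by a map $Z\to W$, so $d\chi$ factors through $H_n(Z;\Zp)$. Hence $d$ kills the Hurewicz kernel.

Conversely, suppose $d'$ kills the Hurewicz kernel of $W$. As $\Zi$ is injective, multiplication by $d'$ on $\pi_nW$ factors through $H_n(W;\Zp)$. So $S$ realizes $d'$ in dimension $n+1$, and Lemma \ref{lower} applies.
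\end{proof}

\section{Maps to the Brown-Peterson Spectrum}

In this section $p$ is any prime. We study the mod $p$ Adams spectral sequence converging to $BP^{-u}(A)=[\Sigma^uA,BP]$, for $A=A_i$ and $A=B_i$. We call $u$ the stem.

\subsection{The $E_2$ Term}

\paragraph{3.1.1} The $E_2$ term for $A$ is $\Ext(H_*A,\FF_p)$ over the exterior algebra on all the Milnor primitives $Q_k$. We denote it by $E_2(A)$. Thus $E_2(S)=\FF_p[v_0,v_1,\ldots]$, with $v_k$ in filtration 1 and stem $2p^k-2$.

Introduce a variable $\xi_0$ of degree 0 and weight 1. Then $N_i$ is the part of weight exactly $i$ in
\[
\FF_p[\xi_0,\xi_1,\ldots]\otimes\Lambda(\tau_1,\tau_2,\ldots).
\]
Up to sign, $Q_0$ and $Q_1$ act as the derivations that kill the $\xi_k$ and satisfy $Q_0\tau_k=\xi_k$ and $Q_1\tau_k=\xi_{k-1}^p$. So the $Q_0$-homology of $N_i$ is spanned by $\xi_0^i$, of degree 0. The $Q_1$-homology is spanned by $\prod\xi_k^{i_k}$, where the $i_k$ are the base $p$ digits of $i$. This monomial has degree $2(i-\sum i_k)=q\,\nu(i!)$.

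\paragraph{3.1.2} Let $E(1)=\Lambda(Q_0,Q_1)$. A finite $E(1)$-module whose two Margolis homologies are one-dimensional is the sum of a free module and a shifted syzygy or cosyzygy of $\FF_p$ \cite[III.16]{A}. By the degrees just computed, $N_i$ contains the $\nu(i!)$-th cosyzygy. In positive filtration, $\Ext_{E(1)}(N_i,\FF_p)$ is therefore the Tate cohomology of $E(1)$, with filtrations raised by $\nu(i!)$ and stems unchanged.

That Tate cohomology consists of $\FF_p[v_0,v_1]$ together with classes in stems $-cq-1$ and filtrations at most $-c$, for $c\ge1$. So for $i\geq 1$, $\Ext_{E(1)}(N_i,\FF_p)$ has a basis of three types of classes.
\begin{itemize}
\item[(I)] The monomial multiples of a free $\FF_p[v_0,v_1]$-generator $g$, in stem 0 and filtration $\nu(i!)$.
\item[(II)] Classes in stem $-cq-1$ and filtration at most $\nu(i!)-c$, for $c\ge1$.
\item[(III)] Classes of filtration 0, in stems at least $1-2i$.
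\end{itemize}
The bottom cell $S\to A_i$ is an isomorphism on $Q_0$-homology, and so becomes an isomorphism on $\Ext_{E(1)}$ when $v_0$ is inverted. Hence we may assume that $g$ restricts to $v_0^{\nu(i!)}$.

\paragraph{3.1.3} Filtering the Koszul complex by the number of factors $v_k$ with $k\geq2$ gives a spectral sequence
\begin{equation}\label{CE}
\Ext_{E(1)}(N_i,\FF_p)\otimes\FF_p[v_2,v_3,\ldots]\Longrightarrow E_2(A_i).
\end{equation}
Its differentials raise Adams filtration by 1 and lower the stem by 1. Each $v_k$ with $k\ge2$ has stem at least $2p^2-2$. So in stem $u$ the classes coming from types (II) and (III) have filtration at most
\[
b(i,u)=\max\Big\{\nu(i!)-1+\frac{u+q+1}{2p^2-2},\ \ \frac{u+2i-1}{2p^2-2}\Big\}.
\]
The classes coming from type (I) map injectively to the corresponding spectral sequence for $S$, which collapses. We conclude:
\begin{equation}\label{inj}
E_2(A_i)\to E_2(S)\ \text{ is injective in stem $u$ and filtration greater than $b(i,u)$.}
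\end{equation}
In particular, $E_2(A_i)$ vanishes in this range when $u$ is odd.

\subsection{Existence and Vanishing}

\begin{thm}\label{BP}
Let $i\ge1$.
\begin{itemize}
\item[(i)] There is a map $g_i\colon A_i\to BP$ of degree $p^{\nu(i!)}$ and Adams filtration $\nu(i!)$.
\item[(ii)] Let $u$ be odd. Every element of $BP^{-u}(A_i)$ or of $BP^{-u+1}(B_i)$ whose Adams filtration exceeds $b(i,u)$ is zero.
\end{itemize}
\end{thm}

\begin{proof}
(i): We have $b(i,-1)<\nu(i!)+1$, because $q<2p^2-2$ and
\[
\frac{2i-2}{2p^2-2}<\frac ip<\Big\lfloor\frac ip\Big\rfloor+1\le\nu(i!)+1.
\]
So the left side of \eqref{CE} vanishes in stem $-1$ and filtration at least $\nu(i!)+1$. Hence $g$ is a permanent cycle in \eqref{CE} and then in the Adams spectral sequence. It restricts to $v_0^{\nu(i!)}$, so a map that it detects has degree $p^{\nu(i!)}$ times a unit. Divide by that unit.

(ii): The Adams filtration on these finitely generated $\Zp$-modules is Hausdorff, so it suffices to prove that the $E_2$ terms vanish in the stated range. For $A_i$ this is \eqref{inj}. For $B_i$, the sequence \eqref{ses} gives an exact sequence
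\[
E_2(\Sigma A_{i-1})\to E_2(B_i)\to E_2(A_i).
\]
Work in stem $u-1$ and filtration greater than $b(i,u)$. The function $b$ is increasing in both variables. So the first group vanishes, and the last injects into $E_2(S)$. The map $E_2(B_i)\to E_2(S)$ factors through the Ext group of $M_1=\langle 1,\tau_0\rangle$, which is killed by $v_0$. Since $v_0$ acts injectively on $E_2(S)$, this map is zero. Hence $E_2(B_i)$ vanishes in the range.
\end{proof}

\begin{cor}\label{odd}
$BP$ realizes $m!$ in dimensions $2m$ and $2m+1$.
\end{cor}

\begin{proof}
Combine Theorem \ref{BP}(i) with \S2.2.1.
\end{proof}

\section{The Dimensions Divisible by $2p$}

It remains to improve $m!$ to $(m-1)!$ in dimension $2m$ when $p$ divides $m$. Subsection 4.1 describes cohomology with $\Zi$ coefficients in terms of Pontrjagin powers. Subsection 4.2 shows that the classes whose powers occur are integral on $Y_{2m}(BP)$. Subsection 4.3 constructs the analogue of the Chern class $c_m$ and finishes the proof of Theorem \ref{main}.

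\subsection{Pontrjagin Powers}

\paragraph{4.1.1} For $x\in H^{2e}(X)$ and $t\ge1$, the iterated Pontrjagin power is a natural class
\[
\mathcal P^tx\in H^{2ep^t}(X;\ZZ/p^{t+1})
\]
that reduces mod $p$ to $x^{p^t}$ \cite{Th}. If $x$ is the reduction of a $\Zp$ class $\tilde x$, then $\mathcal P^tx$ is the reduction of $\tilde x^{p^t}$.

Let $K$ be a finite product of spaces $K(\ZZ/p,r)$, $r\geq1$. For $t\ge1$, the page $E_{t+1}$ of its Bockstein spectral sequence is generated as an algebra by classes $x^{p^t}$ and $\beta_{t+1}(x^{p^t})$, with $x$ of positive even degree \cite[\S5]{B1}, \cite[\S10]{May}. These are represented by the reductions of $\mathcal P^tx$ and $\delta\mathcal P^tx$, where $\delta$ is the Bockstein operator on cohomology with $\ZZ/p^{t+1}$ coefficients.

For a class $w$ with $\ZZ/p^t$ coefficients, write $w/p^t$ for its image with $\Zi$ coefficients.

\begin{lem}\label{pont}
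For each $\gamma\in H^{2i}(K;\Zi)$ there is a class $y\in H^{2i}(K)$ with the following property. Suppose $f\colon X\to K$ pulls back all classes in $H^{2e}(K)$ with $pe\le i$ to integral classes. Then $f^*(\gamma-y/p)$ is the reduction of a decomposable class in $H^{2i}(X;\QQ)$.
\end{lem}

\begin{proof}
Write $\gamma=w/p^{t+1}$, and suppose $t\ge1$. The mod $p$ reduction of $w$ survives to $E_{t+1}$. So there is a polynomial $w_1$ in the classes $\mathcal P^tx$ and $\delta\mathcal P^tx$ such that $w-w_1$ represents zero in $E_{t+1}$. This means that $w-w_1$ agrees mod $p$ with a torsion class $\tau\in H^{2i}(K;\Zp)$. The class $\tau/p^{t+1}$ is zero, since it is the reduction of a rational multiple of $\tau$. Thus $\gamma-w_1/p^{t+1}=w'/p^t$ for some $w'$.

Repeating this step, we write $\gamma$ as the sum of a class $y/p$ and terms of the form $w_1/p^{t+1}$ with $t\geq 1$. Every $x$ that occurs has degree at most $2i/p$. So $f^*\mathcal P^tx$ is the reduction of a $p^t$-th power of a $\Zp$ class, and $f^*\delta\mathcal P^tx=0$. Each $f^*w_1$ is therefore the reduction of a decomposable $\Zp$ class.
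\end{proof}

\paragraph{4.1.2} By Lemma \ref{basic}(ii) we may apply this to the class $\gamma_i$ on $K_i$. Call the resulting class $y_i\in H^{2i}(K_i)$. Taking $X=S^{2i}$ shows that $y_i$ is non-zero on $\pi_{2i}K_i$.

\subsection{Integrality in Low Degrees}

\paragraph{4.2.1} Fix $m=pj$ with $j\geq1$, and set
\[
a=\nu((m-1)!),\qquad \mathcal Y=\Sigma^{2m}I_\ZZ BP,\qquad Y=\Oi\mathcal Y=Y_{2m}(BP).
\]
The Anderson dual of the composite
\[
\Sigma^{-1}B_m\xrightarrow{\ \partial\ }A_{m-1}\xrightarrow{\ g_{m-1}\ }BP
\]
is a map of spectra $\eta\colon\mathcal Y\to U_m$. Let $\mathcal H\subset H^*(Y)$ be the sub-Hopf algebra $\eta^*H^*(K_m)$.

\paragraph{4.2.2} For $t>0$, every map $\Sigma^tB_i\to B_m$ is zero on cohomology, since $H^*B_m$ is generated in degree 0. Its composite with $g_{m-1}\partial$ therefore has Adams filtration at least $a+1$. By Lemma \ref{ineq} of the appendix, $a+1>b(i,2m-2i-1)$ for $1\le i\le j$. Theorem \ref{BP}(ii) now has two consequences for $1\le i\le j$.
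\begin{itemize}
\item[(A)] \emph{For every $\theta\colon\Sigma^{-1}U_m\to U_i$, the composite $\theta\circ\Sigma^{-1}\eta$ is zero.} Indeed, $\theta$ is dual to a map $\Sigma^{2m-2i-1}B_i\to B_m$. So the composite is dual to an element of $BP^{-(2m-2i-2)}(B_i)$ of filtration at least $a+1$.
\item[(B)] \emph{For every $\theta\colon U_m\to U_i$, the class $(\theta\eta)^*\gamma_i$ is the reduction of a rational class.} Indeed, $\theta\eta$ is dual to an element of $BP^{-(2m-2i-1)}(B_i)$ of filtration at least $a+1$, and this restricts to zero on $A_i$. So the composite $\mathcal Y\to U_i\to\Sigma^{2i}IA_i\to\Sigma^{2i+1}I_\ZZ A_i$ is zero. By \eqref{anderson}, criterion $(*)$ applies.
\end{itemize}

\begin{lem}\label{low}
In degrees at most $2j$, the algebra $\mathcal H$ is zero in odd degrees and consists of integral classes in even degrees.
\end{lem}

\begin{proof}
Suppose $x=\eta^*x'$ is a non-zero element of $\mathcal H$ of least odd degree $2i+1$, and that $2i+1<2j$. Then $i\ge1$ because $Y$ is simply connected. By minimality $x$ is primitive. A primitive of odd degree is indecomposable \cite[4.21]{MM}, so $x$ is non-zero on $PH_{2i+1}(Y)$.

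For a simply connected $H$-space of finite type, the homology suspension $\sigma$ maps onto the primitives of odd degree \cite[\S5]{B2}. So $x$ is non-zero on the image of
\[
D_{2i}(\Sigma^{-1}\mathcal Y)\twoheadrightarrow QH_{2i}(\Omega Y)\xrightarrow{\ \sigma\ }H_{2i+1}(Y).
\]
The same natural maps for $U_m$, followed by evaluation of $x'$, define a homomorphism $D_{2i}(\Sigma^{-1}U_m)\to\ZZ/p\subset\Zi$. It is represented by a map $\theta\colon\Sigma^{-1}U_m\to U_i$, and we have shown that $\theta\circ\Sigma^{-1}\eta\ne0$. This contradicts (A).

We treat the even degrees $2i\le2j$ by induction on $i$. Products of elements of $\mathcal H$ of lower degree are integral, by the inductive hypothesis and the first part. By Lemma \ref{span} it remains to consider the classes $f^*y_i$, where $f=\theta\eta$ for some $\theta\colon U_m\to U_i$. The image of $f^*$ lies in $\mathcal H$, so by induction $f$ satisfies the hypothesis of Lemma \ref{pont}. Together with (B), that lemma shows that $f^*y_i/p$ is the reduction of a rational class. So the Bockstein of $f^*y_i$ in $H^{2i+1}(Y;\Zp)$ vanishes, and $f^*y_i$ is integral.
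\end{proof}

\subsection{Proof of the Main Theorem}

\paragraph{4.3.1} We can now remove the last factor.

\begin{thm}\label{even}
If $p$ divides $m$, then $BP$ realizes $(m-1)!$ in dimension $2m$.
\end{thm}

\begin{proof}
By \eqref{cof}, $IB_m$ is the fibre of $IA_m\to IA_{m-1}$, and $I_\QQ A_m\simeq I_\QQ A_{m-1}$. So \eqref{anderson} gives a pullback square
\[
\begin{array}{ccc}
\Sigma^{2m}I_\ZZ A_{m-1}&\longrightarrow&U_m\\
\big\downarrow&&\big\downarrow\\
\Sigma^{2m}I_\QQ A_m&\longrightarrow&\Sigma^{2m}IA_m .
\end{array}
\]
Its top map is dual to $\partial$, up to a sign that we absorb in $\eta$. Precompose with the dual $\mathcal Y\to\Sigma^{2m}I_\ZZ A_{m-1}$ of $g_{m-1}$. By $(*)$, the class $\eta^*\gamma_m$ is the reduction of the class $s\in H^{2m}(Y;\QQ)$ given by the left side of the square. The map $g_{m-1}$ has degree $p^a$ and $A_{m-1}\to A_m$ has degree $p$. So $s$ takes the value $p^{a-1}$ on a generator of $\pi_{2m}Y$.

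By Lemma \ref{low}, the map $\eta\colon Y\to K_m$ satisfies the hypothesis of Lemma \ref{pont} with $i=m$. Hence there is a decomposable class $s'\in H^{2m}(Y;\QQ)$ such that $s-s'$ reduces to $\eta^*y_m/p$. Then $p(s-s')$ reduces to zero in $H^{2m}(Y;\Zi)$, so it comes from a class $c\in H^{2m}(Y;\Zp)$. Decomposables vanish on spheres, so $c$ takes the value $p^a$ on the generator of $\pi_{2m}Y$. Now apply Lemma \ref{dual}(d).
\end{proof}

\paragraph{4.3.2} It remains to assemble the primes.

\begin{proof}[Proof of Theorem \ref{main}]
For every $p$, the spectrum $BP$ realizes $\lfloor(n-1)/2\rfloor!$ in dimension $n$. This is Corollary \ref{odd} if $n$ is odd, or if $n=2m$ with $p\nmid m$, since then $\nu(m!)=\nu((m-1)!)$. In the remaining case it is Theorem \ref{even}. By Lemma \ref{lower}, no smaller power of $p$ is realized.

The spectrum $MU_{(p)}$ for every $p$, and $MSO_{(p)}$ for odd $p$, is a wedge of $BP$ and positive suspensions of $BP$. So its image in homology is the image of $BP$. The map $MSO_{(2)}\to H\ZZ_{(2)}$ has a section \cite{W}. An integer annihilates the cokernel of the map from bordism to homology exactly when it does so after localization at each prime. This gives both formulae.
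\end{proof}

\section{Combinatorial Appendix}

The first subsection proves the injectivity statement used in Theorem \ref{BGint}, by comparing two counts. The second proves the inequality used in \S4.2.2.

\subsection{Counting Admissible Sequences}

\begin{lem}\label{count}
If a map of finite spectra $A\to B_i$ induces the inclusion $N_i\subset M_i$ on homology, then $\pi_kA\to\pi_kB_i$ is injective for $0<k<2i$.
\end{lem}

\paragraph{5.1.1} Call a positive integer $w$ a \emph{weight} if $w=pl+\epsilon$ with $\epsilon\in\{0,1\}$. Let $d(i,k)$ be the number of sequences of weights $w_t=pl_t+\epsilon_t$, $1\le t\le s$, such that
\[
w_1>i,\qquad w_{t+1}>l_t,\qquad \sum_t(ql_t+\epsilon_t-1)=k .
\]
We allow the empty sequence, so $d(i,0)=1$. Removing the first term shows that for $k>0$
\begin{equation}\label{rec}
d(i,k)=\sum_{pl+\epsilon>i}d(l,\ k+1-ql-\epsilon).
\end{equation}
If $0<k<2i$, then each pair $(l,k')$ on the right satisfies $l\ge1$, $k'<k$ and $k'<2l$. For the last of these, use $i\le pl+\epsilon-1$ to get $k'\le2i-ql-\epsilon\le2l+\epsilon-2$.

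\paragraph{5.1.2} We claim that $\pi_kB_i$ has order $p^{d(i,k)}$ for $0\le k<2i$. By \eqref{GLM}, this group is $D_{2i}(S^{2i-k})$. The Hopf algebra $H_*(\Omega^\infty\Sigma^\infty S^{2i-k})$ is primitively generated, so $V=0$ and $D_{2i}$ is the space of primitives of degree $2i$.

By \cite[I.4]{CLM}, the primitives have a basis consisting of the admissible Dyer-Lashof monomials of excess at least $2i-k$, applied to the fundamental class $\iota$. Write such a monomial as
\[
\beta^{1-\epsilon_1}Q^{l_1}\cdots\beta^{1-\epsilon_s}Q^{l_s}\iota\quad(p\text{ odd}),\qquad Q^{w_1-1}\cdots Q^{w_s-1}\iota\quad(p=2).
\]
Admissibility is the condition $w_{t+1}>l_t$. In degree $2i$, the excess condition is $w_1>i$. This proves the claim.

\paragraph{5.1.3} For a comodule $M$, let $\Ext_k(M)$ be the stem $k$ part of the Adams $E_2$ term $\Ext(\FF_p,M)$ over the dual Steenrod algebra, summed over all filtrations. Put $e(i,k)=\dim\Ext_k(M_i)$, so that $e(i,0)=1$. The Ext groups of $M_\infty=H_*H\FF_p$ and $N_\infty=H_*H\Zp$ lie in stem 0. So for $k>0$ we have compatible isomorphisms
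\begin{equation}\label{shift}
\Ext_k(M_i)\cong\Ext_{k+1}(M_\infty/M_i),\qquad \Ext_k(N_i)\cong\Ext_{k+1}(N_\infty/N_i).
\end{equation}

Filter both quotients by weight. If $w=pl+\epsilon$ is a weight, there is the standard isomorphism of comodules
\[
M_w/M_{w-1}\cong\Sigma^{ql+\epsilon}M_l .
\]
It removes the factor $\tau_0^\epsilon$ and lowers each remaining index by one, with $\xi_1\mapsto1$. For other $w$ the quotient is zero. The associated graded of $N_\infty/N_i$ is the direct summand formed by the terms with $\epsilon=0$. The spectral sequence of the weight filtration gives
\begin{equation}\label{bound}
e(i,k)\le\sum_{pl+\epsilon>i}e(l,\ k+1-ql-\epsilon).
\end{equation}

\begin{proof}[Proof of Lemma \ref{count}]
By \eqref{rec}, \eqref{bound} and induction on $k$, we have $e(i,k)\le d(i,k)$ for all $0\le k<2i$. By \S5.1.2 and the Adams spectral sequence for $B_i$, we also have $d(i,k)\le e(i,k)$. So these inequalities, and \eqref{bound}, are equalities.

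Fix $k$ with $0<k<2i$. Equality in \eqref{bound} says that the weight spectral sequence for $M_\infty/M_i$ has $E_1=E_\infty$ in stem $k+1$. The weight spectral sequence for $N_\infty/N_i$ injects into it on $E_1$, hence also on $E_\infty$ in this stem. By \eqref{shift}, $\Ext_k(N_i)\to\Ext_k(M_i)$ is injective.

The equality $e(i,k)=d(i,k)$ says that the Adams spectral sequence for $B_i$ has $E_2=E_\infty$ in stem $k$. A non-zero element of $\pi_kA$ is detected by a non-zero class in $\Ext_k(N_i)$. The image of this class is non-zero in $E_\infty$ for $B_i$, so the image of the element in $\pi_kB_i$ is non-zero.
\end{proof}

\subsection{An Inequality}

\begin{lem}\label{ineq}
If $m=pj$ and $1\le i\le j$, then $b(i,2m-2i-1)<\nu((m-1)!)+1$.
\end{lem}

\begin{proof}
The right side equals $j+\nu((j-1)!)$. The left side is the larger of
\[
\nu(i!)-1+\frac{pj-i+p-1}{p^2-1}\qquad\text{and}\qquad\frac{pj-1}{p^2-1}.
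\]
The second number is less than $j$, because $p\le p^2-1$. If $i<j$, then $\nu(i!)\le\nu((j-1)!)$ and the fraction in the first number is less than $j+1$. If $i=j$, the first number is
\[
\nu((j-1)!)+\nu(j)-1+\frac{j+1}{p+1}.
\]
Since $\nu(j)\le j/2$, the last three terms add up to at most $j/2-1+(j+1)/3<j$.
\end{proof}

\end{document}
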